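\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ve}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{corollary}[stat]{Corollary}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\newtheorem{example}[stat]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Return to equilibrium for the interacting Fermi gas in one dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fermions on the line which interact through a smooth pair potential of finite range. The potential may have any sign and any size, and there is no ultraviolet cutoff. At every positive temperature and every chemical potential, we show that the time-dependent correlation functions have a thermodynamic limit, and that this limit is mixing in time. It follows that initial states of bounded relative entropy return to equilibrium. The proof combines Galilean invariance with a light cone estimate which holds in the Gibbs state.

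\vskip .2cm \noindent{\it Keywords:} Return to equilibrium, Fermi gas, mixing, Lieb--Robinson bounds.

\noindent{\it AMS 2020 subject classification:} Primary: 82C10; Secondary: 82B10, 81V70.

\noindent{\it Running Title:} Mixing of the Fermi gas.
\end{abstract}

\section{Introduction and main results.}

Let spinless fermions move on the circle $\T_L:=\R/L\Z$ under the Hamiltonian
\begin{equation}\label{ham}
H_L:=\sum_{i}\Big(\frac12p_i^2-\mu\Big)+\sum_{i<j}V(x_i-x_j),\qquad p_i:=-i\partial_{x_i},
\end{equation}
which acts on the antisymmetric Fock space over $L^2(\T_L)$. The potential $V\in C_c^\infty(\R)$ is real and even, and $\mu\in\R$. We choose the unit of length so that $V$ is supported in $[-1,1]$, and we let $L\geq 10$ run through the integers. For $\beta\in(0,\infty)$, set
\begin{equation*}
\rho_L:=\frac{e^{-\beta H_L}}{\Tr e^{-\beta H_L}},\qquad \omega_L(A):=\Tr\rho_LA,\qquad \tau^L_t(A):=e^{itH_L}Ae^{-itH_L}.
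\end{equation*}
Suppose that the gas is disturbed in a bounded region and is then left alone. The problem of {\it return to equilibrium} asks whether, in infinite volume, the expectations of local observables converge back to their Gibbs values. It was studied in this form by Robinson \cite{Robinson}; see also \cite{BR}.

The answer is known to be positive for ideal gases and for the XY chain \cite{ArakiXY}, for a Fermi gas with a weak interaction confined to a bounded region \cite{BM}, and for a small system coupled to a free field \cite{JP,BFS}. Each of these systems is free, or is a local perturbation of a free system. Much less is known when the particles interact everywhere in space. Doyon \cite{Doyon} and Ampelogiannis and Doyon \cite{AD} proved ergodicity along almost every ray $x=vt$ for large classes of extended systems, but this says nothing about the particular ray $v=0$. Narnhofer and Thirring \cite{NT} used Galilean invariance to obtain mixing properties of Fermi systems whose interaction is cut off at large relative momenta. Their argument rests on the tracial state, which, unlike a Gibbs state, is invariant under boosts. J\"akel, Narnhofer and Wreszinski \cite{JNW} used Lorentz boosts in a related way, and obtained clustering in time for certain states close to a given thermal state.

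For \eqref{ham}, the infinite volume dynamics is itself an issue, because velocities and local densities are unbounded. Time-dependent correlations of dilute gases were constructed by Ruelle \cite{Ruelle}; see \cite[Section 6.3]{BR}. Lieb--Robinson bounds for continuum fermions were proved in \cite{GNRS,HLS} for interactions with an ultraviolet regularisation. In this paper we settle both questions for \eqref{ham}, for all $V$, $\beta$ and $\mu$.

We write $a(f)$ and $a^*(f)$ for the annihilation and creation operators. For an interval $J$, let $\sA(J)$ be the unital $C^*$-algebra generated by the $a(f)$ with $f\in L^2(J)$. Let $\sA_\loc$ be the union of the $\sA(J)$ over all bounded $J\subset\R$. We identify $(-L/2,L/2)$ with an arc of $\T_L$, so that each element of $\sA_\loc$ acts on the Fock space once $L$ is large. We start with the thermodynamic limit.

\begin{theorem}\label{limit}
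For all $A,B_1,B_2\in\sA_\loc$ and $t\in\R$, the limits
\begin{equation*}
\omega(A):=\lim_{L\to\infty}\omega_L(A)\quad\text{and}\quad G_t(B_1,A,B_2):=\lim_{L\to\infty}\omega_L\big(B_1\tau^L_t(A)B_2\big)
\end{equation*}
exist.
\end{theorem}

The main result says that the limit is mixing.

\begin{theorem}\label{mixing}
For all $A,B_1,B_2\in\sA_\loc$,
\begin{equation*}
\lim_{|t|\to\infty}G_t(B_1,A,B_2)=\omega(A)\,\omega(B_1B_2).
\end{equation*}
\end{theorem}

Taking $B_1=B_2^*$ gives return to equilibrium after a local operation. More general initial states can be described by the relative entropy $\Ent(\sigma|\rho):=\Tr\sigma(\log\sigma-\log\rho)$.

\begin{corollary}\label{return}
Let $\sigma_L$ be density matrices, given for $L$ in an infinite set of integers, with $\sup_L\Ent(\sigma_L|\rho_L)<\infty$. Suppose that $\Tr\sigma_LA$ converges as $L\to\infty$ for each $A\in\sA_\loc$. Then, for each $A\in\sA_\loc$,
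\begin{equation*}
\lim_{|t|\to\infty}\lim_{L\to\infty}\Tr\sigma_L\tau_t^L(A)=\omega(A).
\end{equation*}
\end{corollary}

The convergence assumption always holds along a subsequence. We know of no earlier proof of return to equilibrium for a gas with a non-zero translation invariant pair potential. There are three main steps.
\begin{itemize}
\item We bound all moments of the momentum distribution, uniformly in $L$. This lets us replace $H_L$ by a sum of bounded local terms, with an error which is small in the Gibbs state. As a result, an observable at time $t$ sees only the particles within distance $R=|t|^{3/2}$. Truncation in a stationary state was used for lattice bosons by Kuwahara and Saito \cite{KS}.
\item We give these particles a common velocity $v=y/t$, which shifts the observable by $y$. Trading time for space through a time-dependent boost is an idea from \cite{NT,JNW}. The new point is that the boost can be confined to the light cone. It then has relative entropy of order $v^2R\to0$, and so it barely changes the Gibbs state. Entropy estimates of this kind are familiar from the Mermin--Wagner theorem \cite{FP}.
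\item We average over $y$, which requires ergodicity in space. We obtain this by exchanging two copies of the gas on a long interval at a bounded cost in energy, in the spirit of Araki's uniqueness theorem for spin chains \cite{Araki}.
\end{itemize}
The second step is restricted to one dimension. We also make no claim about the rate of convergence in Theorem \ref{mixing}.

Section 2 contains the estimates on the Gibbs state and on truncated dynamics. Theorem \ref{limit} is proved in Section 3, and Theorem \ref{mixing} and Corollary \ref{return} in Section 4. Section 5 gives some further consequences and covers particles with spin and mixtures.

Constants are denoted by $c$, $c_m$, $c_\ve$ and so on. They may change at each occurrence and may depend on $V$, $\beta$ and $\mu$. They do not depend on $L$ unless this is indicated.

\section{Preliminaries.}

We usually drop $L$ from $H_L$, $\rho_L$ and $\tau^L_t$. We write $W$ for the interaction in \eqref{ham}, $N$ for the number of particles, $P:=\sum_ip_i$ and $K_m:=\sum_ip_i^{2m}$. We also set $\langle k\rangle:=1+|k|$. Translations act by $T_y(a(f)):=a(f(\cdot-y))$. An observable is {\it even} or {\it odd} according to its sign under $a(f)\mapsto-a(f)$. An even observable commutes with every observable supported in a disjoint interval.

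The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Set
\begin{equation*}
\Omega:=\rho^{1/2}\quad\text{and}\quad |Z|_L:=\|\Omega Z\Omega\|_1.
\end{equation*}
Then $|\omega_L(Z)|\leq|Z|_L\leq\|Z\Omega\|_2\leq\|Z\|$. Moreover, $|Z|_L$ is unchanged if $Z$ is conjugated by a unitary which commutes with $\rho$.

We will use three standard facts about density matrices $\sigma$ and $\rho$; see \cite{OP}. The first is Pinsker's inequality,
\begin{equation}\label{pinsker}
\|\sigma-\rho\|_1^2\leq2\Ent(\sigma|\rho).
\end{equation}
The second is $\lambda\Tr\sigma D\leq\Ent(\sigma|\rho)+\log\Tr\rho e^{\lambda D}$ for bounded self-adjoint $D$. When $0\leq D\leq M$ and $\lambda>0$, it gives
\begin{equation}\label{entropy}
\Tr\sigma D\leq\frac{\Ent(\sigma|\rho)}{\lambda}+\frac{e^{\lambda M}}{\lambda M}\Tr\rho D.
\end{equation}
The third holds when $\rho$ is the Gibbs state of $H$ and $U$ is unitary:
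\begin{equation}\label{work}
\Ent(U^*\rho U|\rho)=\beta\Tr\rho\,(UHU^*-H).
\end{equation}

Divide $\T_L$ into the unit intervals $I=[j,j+1)$, and let $n_I$ be the number of particles in $I$. The next lemma is a local form of the exclusion principle, of the type introduced in \cite{DL}.

\begin{lemma}\label{exclusion}
For each integer $m\geq1$, we have $\sum_In_I^{2m+1}\leq c_m(K_m+L)$ as quadratic forms.
\end{lemma}

\begin{proof}
Let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of the form $\int_I|f^{(m)}|^2$ on $H^m(I)$. Cut $I$ into $l$ equal pieces. If $f$ is orthogonal on each piece to the polynomials of degree less than $m$, then Poincar\'e's inequality gives $\int_I|f^{(m)}|^2\geq cl^{2m}\int_I|f|^2$. Hence $\lambda_{ml+1}\geq cl^{2m}$, and so $\lambda_1+\dots+\lambda_n\geq cn^{2m+1}-c'$.

Now fix the labels of the $n$ particles which lie in $I$, and fix the positions of the others. A wave function $\Psi$ is antisymmetric in the remaining variables, so
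\begin{equation*}
\sum_{i}\int_{I^n}|\partial_i^m\Psi|^2\geq(\lambda_1+\dots+\lambda_n)\int_{I^n}|\Psi|^2.
\end{equation*}
We integrate over the other positions, and sum over the sets of labels and over $I$.
\end{proof}

\begin{remark}\label{domain}
Since $|W|\leq c\sum_In_I^2$, the lemma gives $H\geq\frac14K_1-cL$. Thus $\rho$ is well defined. The lemma also gives $N^3\leq c_L(1+K_1)$. Multiplication by $V(x_i-x_j)$ is bounded on the domain of $(1+K_1)^s$, uniformly in $N$, as one sees by expanding $V$ in a Fourier series. Therefore
\begin{equation*}
\|(1+K_1)^sW\Psi\|\leq c_{s,L}\|(1+K_1)^{s+2/3}\Psi\|\quad\text{for}\quad s\geq0.
\end{equation*}
It follows that $H^k$ and $K_1^k$ have the same domain for every $k$. The eigenvectors of $H$ thus lie in $\sD:=\bigcap_k\mathrm{Dom}(K_1^k)$, and every $K_1^k\Omega$ is Hilbert--Schmidt. In particular, $\omega_L(K_m)<\infty$ for each $L$ and $m$. Identities between unbounded operators will be understood on $\sD$. If $h$ is symmetric, $h\Omega$ is Hilbert--Schmidt and $Y$ is bounded, then $\Omega[h,Y]\Omega$ stands for $(h\Omega)^*Y\Omega-\Omega Y(h\Omega)$.
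\end{remark}

For $p\in(2\pi/L)\Z$, let $d_p:=a(L^{-1/2}e^{ipy})$ and $\nu_p:=\omega_L(d_p^*d_p)\in(0,1)$. By translation invariance, $\omega_L(d_p^*d_q)=0$ when $p\neq q$.

\begin{proposition}\label{moments}
For each integer $m\geq0$,
\begin{equation*}
\omega_L(K_m)=\sum_pp^{2m}\nu_p\leq c_mL.
\end{equation*}
Consequently, $\omega_L(n_I^3)\leq c$.
\end{proposition}

\begin{proof}
We use the energy--entropy inequality
\begin{equation*}
\beta\,\omega_L(X^*[H,X])\geq\omega_L(X^*X)\log\frac{\omega_L(X^*X)}{\omega_L(XX^*)},
\end{equation*}
which is Jensen's inequality in an eigenbasis of $H$; see \cite[Theorem 5.3.15]{BR}. Take $X=d_p$, so that $[H,d_p]=-(p^2/2-\mu)d_p+[W,d_p]$. Since $\nu\log(1/\nu)\leq s\nu+e^{-s}$, the choice $s=\beta p^2/4$ yields
\begin{equation*}
\Big(\frac{p^2}4-\mu\Big)\nu_p\leq\beta^{-1}e^{-\beta p^2/4}+\omega_L(d_p^*[W,d_p]).
\end{equation*}
Let $m\geq1$, multiply by $p^{2m}$ and sum over $p$. Because $\nu_p\leq1$, we have $|\mu|\,\omega_L(K_m)\leq\frac1{16}\omega_L(K_{m+1})+c_mL$. Hence
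\begin{equation}\label{first}
\frac3{16}\omega_L(K_{m+1})\leq c_mL+\Big|\omega_L\Big(\sum_ip_i^{2m}\Phi_i\Big)\Big|,\qquad\Phi_i:=\sum_{l\neq i}V(x_i-x_l).
\end{equation}
For a unit vector $\Psi\in\sD$,
\begin{equation*}
\Big|\sum_i\langle\Psi,p_i^{2m}\Phi_i\Psi\rangle\Big|\leq\frac1{16}\langle\Psi,K_{m+1}\Psi\rangle+4\sum_i\|p_i^{m-1}\Phi_i\Psi\|^2.
\end{equation*}

To bound the last sum, let $x_i$ vary in $I$ while the other particles are fixed. Let $n$ be the number of those within distance one of $I$. Then $|\partial_i^j\Phi_i|\leq c_jn$. For $0\leq j\leq m-1$ and $0<\lambda\leq1$, we have the interpolation inequality
\begin{equation*}
\int_I|f^{(j)}|^2\leq c_m\lambda^{m+1-j}\int_I|f^{(m+1)}|^2+c_m\lambda^{-j}\int_I|f|^2.
\end{equation*}
Take $\lambda=\ve/(1+n)$, where $\ve\in(0,1)$. Leibniz's rule then gives
\begin{equation*}
\int_I|\partial_i^{m-1}(\Phi_i\Psi)|^2\,\d x_i\leq c_m\ve^2\int_I|\partial_i^{m+1}\Psi|^2\,\d x_i+c_{m,\ve}(1+n)^{m+1}\int_I|\Psi|^2\,\d x_i.
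\end{equation*}
After integrating over the other variables and summing over $i$ and $I$, we find
\begin{equation*}
\sum_i\|p_i^{m-1}\Phi_i\Psi\|^2\leq c_m\ve^2\langle\Psi,K_{m+1}\Psi\rangle+c_{m,\ve}\sum_I\langle\Psi,(1+n_I^{m+2})\Psi\rangle.
\end{equation*}
Fix $\ve$ small. Since $m+2<2m+3$, Young's inequality and Lemma \ref{exclusion} show that the right-hand side is at most $\frac1{64}\langle\Psi,K_{m+1}\Psi\rangle+c_mL$.

The last term in \eqref{first} is therefore at most $\frac18\omega_L(K_{m+1})+c_mL$. As $\omega_L(K_{m+1})$ is finite, it is at most $c_mL$. The bounds for $K_0$ and $K_1$ follow from the one for $K_2$ and $\nu_p\leq1$. The final assertion follows from Lemma \ref{exclusion} and translation invariance.
\end{proof}

We next split $H$ into local pieces. Fix three real smooth functions:
\begin{itemize}
\item $\theta$, supported in $(-1,1)$, with $\sum_{x\in\Z}\theta(\cdot-x)=1$;
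\item $\eta$, supported in $(-3,3)$, with $0\leq\eta\leq1$ and $\eta=1$ on $[-2,2]$;
\item $\chi$, supported in $(-3,3)$, with $\chi(y)=y$ on $[-2,2]$.
\end{itemize}
For $x\in\Z/L\Z$, let $|x|$ be its distance to $0$. Set $\theta_x:=\theta(\cdot-x)$, $J_x:=(x-\pi,x+\pi)$ and $\sA_x:=\sA(J_x)$. A {\it phase} is a real smooth function $\varphi$ on $J_x$ with $|\varphi^{(j)}|\leq\|\chi^{(j)}\|_\infty$ for all $j\geq1$. Given a phase, define
\begin{equation*}
h_x^\varphi:=\sum_i\Big(\frac12(p-\varphi')\theta_x(p-\varphi')-\mu\theta_x\Big)_i+\frac12\sum_{i\neq l}\theta_x(x_i)V(x_i-x_l),
\end{equation*}
where the subscript $i$ means that the operator acts on the $i$th particle. Thus $H=\sum_xh_x^0$.

Let $e_k(y):=(2\pi)^{-1/2}e^{iky}$ for $k\in\Z$, and put $a_k:=a\big(e^{i\varphi}(\eta e_k)(\cdot-x)\big)$. Then $\|a_k\|\leq1$. Expansion in a Fourier series on $J_x$ gives
\begin{equation}\label{series}
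h_x^\varphi=\sum_\alpha b_\alpha M_\alpha.
\end{equation}
Here either $\alpha=(j,k)$ and $M_\alpha=a_j^*a_k$, or $\alpha=(j,j',k,k')$ and $M_\alpha=a_j^*a_{j'}^*a_{k'}a_k$. The coefficients are
\begin{align*}
b_{jk}&=\Big(\frac{jk}2-\mu\Big)\int\theta\,\bar e_je_k\,\d y,\\
b_{jj'kk'}&=\frac12\iint\theta(y)V(y-y')\,(\bar e_je_k)(y)\,(\bar e_{j'}e_{k'})(y')\,\d y\,\d y'.
\end{align*}
They do not depend on $x$, $\varphi$ or $L$, and the $M_\alpha$ do not change if a constant is added to $\varphi$. Write $\alpha=(\mathbf j,\mathbf k)$, where $\mathbf j$ and $\mathbf k$ list the creation and annihilation indices, and use the maximum norm for these vectors. Since $\theta$ and $V$ are smooth,
\begin{equation}\label{coeff}
|b_\alpha|\leq c_m\langle\alpha\rangle^2\langle\mathbf j-\mathbf k\rangle^{-m}\quad\text{for all}\quad m.
\end{equation}
For $\Psi\in\sD$, the norm $\|a_k\Psi\|$ decays faster than any power of $k$. So \eqref{series} converges absolutely on $\sD$. For $\Lambda\geq1$, set
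\begin{equation*}
h_x^{\varphi,\Lambda}:=\sum_{|\alpha|\leq\Lambda}b_\alpha M_\alpha.
\end{equation*}
This is an even self-adjoint element of $\sA_x$, and $\|h_x^{\varphi,\Lambda}\|\leq c\Lambda^3$ by \eqref{coeff}. We measure the dependence of a bounded operator $Y$ on the region $J_x$ by
\begin{equation*}
F_x(Y):=\sup\{\|[X,Y]\|:\ X\in\sA_x\text{ even},\ \|X\|\leq1\}.
\end{equation*}

\begin{lemma}\label{cell}
For every phase $\varphi$, every bounded $Y$ and every $m$,
\begin{align}
\big|[h_x^\varphi-h_x^{\varphi,\Lambda},Y]\big|_L&\leq c_m\Lambda^{-m}\|Y\|,\label{near}\\
\big|[h_x^\varphi,Y]\big|_L+\big|[h_x^{\varphi,\Lambda},Y]\big|_L&\leq c\,\big(\|Y\|F_x(Y)\big)^{1/2}.\label{far}
\end{align}
\end{lemma}

\begin{proof}
Write $a_k=a(f)$. Integration by parts gives
\begin{equation*}
\Big|\int f(y)e^{-ipy}\,\d y\Big|\leq c_m\langle p-k\rangle^{-m}\leq c_m\langle p\rangle^m\langle k\rangle^{-m}.
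\end{equation*}
Hence, by Proposition \ref{moments},
\begin{equation}\label{mode}
\|a_k\Omega\|_2^2=\frac1L\sum_p\nu_p\Big|\int f(y)e^{-ipy}\,\d y\Big|^2\leq c_m\langle k\rangle^{-2m}.
\end{equation}
Either annihilation operator in $M_\alpha$ can be moved to the right end, and the other factors have norm at most one. The same is true of $M_\alpha^*$. Therefore
\begin{equation*}
s_\alpha:=\|M_\alpha\Omega\|_2+\|M_\alpha^*\Omega\|_2\leq c_m\big(\langle\mathbf k\rangle^{-m}+\langle\mathbf j\rangle^{-m}\big).
\end{equation*}
If $|\mathbf j-\mathbf k|\leq|\alpha|/2$, then both $|\mathbf j|$ and $|\mathbf k|$ are at least $|\alpha|/2$, so $s_\alpha$ is small. Otherwise $b_\alpha$ is small by \eqref{coeff}. In both cases,
\begin{equation*}
|b_\alpha|s_\alpha^{1/2}\leq c_m\langle\alpha\rangle^{-m}\quad\text{for all}\quad m.
\end{equation*}
In particular, \eqref{series} converges in Hilbert--Schmidt norm when applied to $\Omega$. Now $|[M_\alpha,Y]|_L$ is at most $s_\alpha\|Y\|$, and it is also at most $F_x(Y)$. So it is at most $(s_\alpha\|Y\|F_x(Y))^{1/2}$. Summing over all $\alpha$ gives \eqref{far}. Summing over $|\alpha|>\Lambda$ and using $F_x(Y)\leq2\|Y\|$ gives \eqref{near}.
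\end{proof}

The truncated terms satisfy the bound of Lieb and Robinson \cite{LR}. We recall the argument, since we need the dependence on the size of the terms.

\begin{lemma}\label{LRbound}
Let $g_x\in\sA_x$ be even and self-adjoint with $\|g_x\|\leq\kappa$, and let $\gamma_t$ be the evolution generated by $\sum_xg_x$. If $A\in\sA([-r,r])$, then
\begin{equation*}
F_x(\gamma_t(A))\leq2\|A\|\exp\big(r+4+c\kappa|t|-|x|\big).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $t\geq0$. Let $X\in\sA_x$ be even with $\|X\|\leq1$. It commutes with $g_y$ unless $|y-x|\leq6$. Set $X_t:=\gamma_{-t}(X)$, $Q_t:=\sum_{|y-x|\leq6}\gamma_{-t}(g_y)$ and $f(t):=[X_t,A]$. By the Jacobi identity,
\begin{equation*}
f'(t)=-i[Q_t,f(t)]+i[X_t,[Q_t,A]].
\end{equation*}
The first term generates a unitary conjugation, and $\|f(t)\|=\|[X,\gamma_t(A)]\|$. Hence
\begin{equation*}
F_x(\gamma_t(A))\leq F_x(A)+2\kappa\sum_{|y-x|\leq6}\int_0^tF_y(\gamma_s(A))\,\d s.
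\end{equation*}
Also $F_x(A)=0$ for $|x|\geq r+4$. Thus $u(t):=\max_xe^{|x|}F_x(\gamma_t(A))$ satisfies
\begin{equation*}
u(t)\leq2\|A\|e^{r+4}+26e^6\kappa\int_0^tu(s)\,\d s,
\end{equation*}
and Gronwall's inequality finishes the proof.
\end{proof}

Our errors will be small in the seminorm $|\cdot|_L$. The last lemma of this section shows that they stay small when placed between two local observables.

\begin{lemma}\label{insert}
Let $B_1,B_2\in\sA_\loc$ and $\ve>0$. There is a constant $c_\ve$, depending also on $B_1$ and $B_2$, such that for all large $L$ and all bounded operators $Z$,
\begin{equation*}
|\omega_L(B_1ZB_2)|\leq\ve\|Z\|+c_\ve|Z|_L.
\end{equation*}
\end{lemma}

\begin{proof}
We claim that for each $B\in\sA_\loc$ and $\delta>0$ there are operators $B'$, depending on $L$, with
\begin{equation}\label{swapside}
\|B'\|\leq c_{B,\delta}\quad\text{and}\quad\|B\Omega-\Omega B'\|_2\leq\delta.
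\end{equation}
Grant this, and apply it to $B_1^*$ and $B_2$ to obtain $B_1'$ and $B_2'$. Then $\omega_L(B_1ZB_2)=\Tr\,(B_1^*\Omega)^*ZB_2\Omega$ differs from $\Tr\,(B_1')^*\Omega Z\Omega B_2'$ by at most $\delta(\|B_1\|+\|B_2\|+\delta)\|Z\|$. The lemma follows.

By approximation in norm, it is enough to prove \eqref{swapside} when $B$ is a product of operators $a(f)$ and $a^*(f)$ with $f\in C_c^\infty(\R)$. Take $\varphi=0$. The anticommutator of $a_k$ with each factor of $B$ is a number which decays faster than any power of $k$. Together with \eqref{mode}, this gives $\|a_kB\Omega\|_2\leq c_{B,m}\langle k\rangle^{-m}$. By \eqref{series} and \eqref{coeff}, both $\|h_x^0B\Omega\|_2$ and $\|Bh_x^0\Omega\|_2$ are at most $c_B$. Only boundedly many $h_x^0$ fail to commute with $B$, so $\|[H,B]\Omega\|_2\leq c_B$.

Let $g$ be the centred Gaussian density of variance $\lambda^2$, and set
\begin{equation*}
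B_\lambda:=\int g(s)\tau_s(B)\,\d s\quad\text{and}\quad B':=\int g(s+i\beta/2)\tau_s(B)\,\d s.
\end{equation*}
Work in an eigenbasis of $H$, and let $E$ be the energy of the row minus that of the column. The matrix entries of $B_\lambda$ and $B'$ are those of $B$ multiplied by $e^{-\lambda^2E^2/2}$ and $e^{\beta E/2-\lambda^2E^2/2}$ respectively. It follows that
\begin{equation*}
B_\lambda\Omega=\Omega B'\quad\text{and}\quad\|(B-B_\lambda)\Omega\|_2\leq\lambda\|[H,B]\Omega\|_2.
\end{equation*}
Since $\|B'\|\leq e^{\beta^2/(8\lambda^2)}\|B\|$, we obtain \eqref{swapside} by taking $\lambda$ small.
\end{proof}

\section{Proof of Theorem \ref{limit}.}

We deal first with the state and then with the dynamics. For $A\in\sA_\loc$, set
\begin{equation*}
\bar A_n:=\frac1n\sum_{y=1}^nT_y(A).
\end{equation*}

\begin{proposition}\label{static}
For every $A\in\sA_\loc$, the limit $\omega(A)=\lim_L\omega_L(A)$ exists, and
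\begin{equation}\label{ergodic}
\lim_{n\to\infty}\omega\big((\bar A_n-\omega(A))^*(\bar A_n-\omega(A))\big)=0.
\end{equation}
\end{proposition}

\begin{proof}
By linearity we may assume that $A$ is self-adjoint, is even or odd, and lies in $\sA([-r,r])$ for an integer $r$. If $A$ is odd, then $\omega_L(A)=0$. Distant translates of $A$ anticommute, so $\|\bar A_n^2\|\leq c_A/n$ and we are done.

Let $A$ be even. The local algebras are separable, so every sequence of integers tending to infinity has a subsequence along which $\omega_L$ converges on $\sA_\loc$. Let $\omega'$ and $\omega''$ be two such limits, taken along $L'$ and $L''$. Both are translation invariant. Set
\begin{equation*}
X^\pm:=\frac1n\sum_{y=1}^nT_{\pm(y+r+1)}(A).
\end{equation*}
By the mean ergodic theorem in the GNS space of $\omega'$, the vectors corresponding to $X^+$ and $X^-$ have the same limit. That is,
\begin{equation}\label{leftright}
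\lim_{n\to\infty}\omega'\big((X^+-X^-)^2\big)=0.
\end{equation}

Now take two copies of the gas, on the Fock space over $L^2(\T_{L'})\oplus L^2(\T_{L''})$. Their Hamiltonian is $\mathbf H:=H_{L'}+H_{L''}$, with Gibbs state $\boldsymbol\rho$. We mark the copies by subscripts $1$ and $2$. Let $\ell:=n+2r+3$, and take $L'$ and $L''$ much larger than $\ell$. Choose a smooth function $\vartheta$ which vanishes outside $(0,\ell)$, equals $\pi/2$ on $[1,\ell-1]$ and satisfies $|\vartheta'|\leq c$. On $[0,\ell]$, a one-particle wave function has two components. Let $U$ be the second quantisation of the unitary which rotates these components through the angle $\vartheta(y)$ at each $y\in[0,\ell]$, and is the identity elsewhere. Since $A$ is even,
\begin{equation}\label{exchange}
UX_1^+U^*=X_2^+\quad\text{and}\quad UX_1^-U^*=X_1^-.
\end{equation}

We bound the mean of $U\mathbf HU^*-\mathbf H$ in the state $\boldsymbol\rho$. The one-particle kinetic energy changes by $\frac12(\vartheta')^2$ plus a term which moves a particle from one copy to the other. The latter has mean zero, because $\boldsymbol\rho$ commutes with the particle number of each copy.

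The interaction of two particles is $V(x_i-x_j)$ times the projection onto the states in which they belong to the same copy. This projection is unchanged when both particles are rotated through the same angle. So only pairs with one member in $[0,1]\cup[\ell-1,\ell]$ contribute. The change in the interaction is therefore bounded by $c$ times the square of the number of particles in $[-1,2]\cup[\ell-2,\ell+1]$. Proposition \ref{moments} and \eqref{work} now give
\begin{equation*}
\Ent(U^*\boldsymbol\rho U|\boldsymbol\rho)\leq c,
\end{equation*}
uniformly in $n$, $L'$ and $L''$.

Apply \eqref{entropy} with $\sigma=U^*\boldsymbol\rho U$ and $D=(X_1^+-X_1^-)^2$. By \eqref{exchange}, the left-hand side is $\Tr\boldsymbol\rho\,(X_2^+-X_1^-)^2$. The two copies are independent, so letting $L',L''\to\infty$ yields
\begin{equation*}
\Var_{\omega''}(X^+)+\Var_{\omega'}(X^-)+\big(\omega''(A)-\omega'(A)\big)^2\leq\frac c\lambda+c_{\lambda,A}\,\omega'\big((X^+-X^-)^2\big).
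\end{equation*}
Let $n\to\infty$, use \eqref{leftright}, and then let $\lambda\to\infty$. We find that $\omega'(A)=\omega''(A)$, so the limit exists. We also find that $\Var_\omega(X^+)\to0$, which is \eqref{ergodic}.
\end{proof}

We now compare the true dynamics with a truncated one. We include a velocity $v$, which will be needed in the next section. Let $R$ be large, $L\geq10R$ and $|v|\leq1$. Set
\begin{equation*}
\Lambda:=R^{1/12},\qquad\chi_R(y):=R\chi(y/R),\qquad U_v:=\prod_ie^{iv\chi_R(x_i)}.
\end{equation*}
Both $v\chi_R$ and $y\mapsto v(y-x)$ are phases on $J_x$. Define
\begin{align*}
H^v&:=\sum_xh_x^{v(\cdot-x)}=H-vP+\frac12v^2N,\\
\tilde H^v&:=\sum_xh_x^{v\chi_R,\Lambda}=U_v\tilde H^0U_v^*.
\end{align*}
Let $\tau^v_t$ and $\gamma^v_t$ be the evolutions generated by $H^v$ and $\tilde H^v$, so that $\tau_t^0=\tau_t$. Let $\hat\gamma_t$ be the evolution generated by $\sum_{|x|\leq R}h_x^{0,\Lambda}$. Note that $\hat\gamma_t(A)$ is an element of $\sA_\loc$ which depends on $R$ but not on $L$.

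\begin{proposition}\label{approx}
Let $A\in\sA([-r,r])$. There is an $R_0$, depending on $r$, such that for $R\geq R_0$, $L\geq10R$, $|v|\leq1$ and $|t|\leq R^{2/3}$,
\begin{equation*}
\big|\tau_t^v(A)-\gamma_t^v(A)\big|_L\leq\frac{c\|A\|}R\quad\text{and}\quad\big\|\gamma_t^0(A)-\hat\gamma_t(A)\big\|\leq\frac{c\|A\|}R.
\end{equation*}
\end{proposition}

\begin{proof}
We treat $t\geq0$; the other case is the same. For $0\leq s\leq t$ we have $\Lambda^3s\leq R^{11/12}$. If $R_0$ is large, Lemma \ref{LRbound} therefore gives
\begin{equation}\label{cone}
F_x(\gamma_s^v(A))\leq2\|A\|e^{R/2-|x|}.
\end{equation}
The operator $H^v$ commutes with $\Omega$, the product $H^v\Omega$ is Hilbert--Schmidt, and $\tilde H^v$ is bounded. So $s\mapsto\Omega\,\tau^v_{t-s}(\gamma_s^v(A))\,\Omega$ is differentiable in trace norm. Integrating its derivative, we obtain
\begin{equation*}
\big|\tau_t^v(A)-\gamma_t^v(A)\big|_L\leq\int_0^t\sum_x\big|[h_x^{v(\cdot-x)}-h_x^{v\chi_R,\Lambda},\gamma_s^v(A)]\big|_L\,\d s.
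\end{equation*}
If $|x|\leq R$, the two phases differ by a constant on $J_x$, and \eqref{near} applies. If $|x|>R$, we use \eqref{far} and \eqref{cone}. The right-hand side is thus at most
\begin{equation*}
c_m\|A\|R^{2/3}\Big(R\Lambda^{-m}+\sum_{|x|>R}e^{R/4-|x|/2}\Big).
\end{equation*}
Taking $m=36$ proves the first inequality. In the same way,
\begin{equation*}
\big\|\gamma_t^0(A)-\hat\gamma_t(A)\big\|\leq\int_0^t\sum_{|x|>R}\|h_x^{0,\Lambda}\|\,F_x(\gamma_s^0(A))\,\d s,
\end{equation*}
and \eqref{cone} proves the second.
\end{proof}

\noindent{\it Proof of Theorem \ref{limit}.}
The first limit exists by Proposition \ref{static}. Fix $t$ and $\ve>0$. For large $R$, Proposition \ref{approx} gives $|\tau_t(A)-\hat\gamma_t(A)|_L\leq c\|A\|/R$. Since $B_1\hat\gamma_t(A)B_2$ is local and does not depend on $L$, Lemma \ref{insert} and Proposition \ref{static} yield
\begin{equation}\label{cauchy}
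\limsup_{L\to\infty}\big|\omega_L(B_1\tau_t(A)B_2)-\omega(B_1\hat\gamma_t(A)B_2)\big|\leq2\ve\|A\|+\frac{c_\ve\|A\|}R.
\end{equation}
The right-hand side can be made as small as we wish. Hence $\omega_L(B_1\tau_t(A)B_2)$ is a Cauchy sequence. \qed

\section{Proofs of Theorem \ref{mixing} and Corollary \ref{return}.}

We keep the notation of the previous section. The following lemma bounds the effect of the local boost $U_v$ on the Gibbs state.

\begin{lemma}\label{cost}
We have $\|U_v^*\rho U_v-\rho\|_1\leq c|v|\sqrt R$.
\end{lemma}

\begin{proof}
Conjugation by $U_v$ leaves $W$ and $N$ unchanged, and it replaces $p$ by $p-v\chi_R'$. Thus
\begin{equation*}
U_vHU_v^*-H=\sum_i\Big(-\frac v2(p\chi_R'+\chi_R'p)+\frac{v^2}2(\chi_R')^2\Big)_i.
\end{equation*}
Recall that $\omega_L(d_p^*d_q)=0$ for $p\neq q$. The mean of this operator is therefore
\begin{equation*}
\frac1L\sum_p\nu_p\int\Big(-vp\,\chi_R'+\frac{v^2}2(\chi_R')^2\Big)\,\d y=\frac{v^2}2\,\frac{\omega_L(N)}L\int(\chi_R')^2\,\d y\leq cv^2R.
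\end{equation*}
Here we used $\int\chi_R'\,\d y=0$ and Proposition \ref{moments}. The result follows from \eqref{work} and \eqref{pinsker}.
\end{proof}

We can now show that at large times the position of $A$ does not matter.

\begin{proposition}\label{shift}
For all $A,B_1,B_2\in\sA_\loc$ and $y\in\R$,
\begin{equation*}
\lim_{|t|\to\infty}\big|G_t(B_1,T_y(A),B_2)-G_t(B_1,A,B_2)\big|=0.
\end{equation*}
\end{proposition}

\begin{proof}
Take
\begin{equation*}
v:=y/t\quad\text{and}\quad R:=|t|^{3/2}.
\end{equation*}
Below, $o(1)$ denotes a quantity which tends to zero as $|t|\to\infty$, uniformly in $L\geq10R$. We use the following consequence of $\|a(f)\|=\|f\|_{L^2}$. If unitaries $u$ converge strongly to the identity, then the automorphisms $a(f)\mapsto a(uf)$ converge to the identity in norm on each fixed observable.

The operators $H$, $P$ and $N$ commute, and $vt=y$. Hence
\begin{equation*}
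\tau_t^v(A)=\tau_t\Big(T_y\big(e^{iv^2tN/2}Ae^{-iv^2tN/2}\big)\Big).
\end{equation*}
Since $v^2t=y^2/t\to0$, we have $\|\tau_t^v(A)-\tau_t(T_y(A))\|=o(1)$. Proposition \ref{approx} and Lemma \ref{insert}, used once with velocity $v$ and once with velocity $0$, now give
\begin{align}
\omega_L\big(B_1\tau_t(T_y(A))B_2\big)&=\omega_L\big(B_1\gamma_t^v(A)B_2\big)+o(1),\label{one}\\
\omega_L\big(B_1\tau_t(A)B_2\big)&=\omega_L\big(B_1\gamma_t^0(A)B_2\big)+o(1).\label{two}
\end{align}

It remains to compare the right-hand sides. For a fixed $X\in\sA_\loc$, write $X_v:=U_v^*XU_v$. Once $R$ is large, $X_v$ is the image of $X$ under the automorphism induced by $f(z)\mapsto e^{-ivz}f(z)$. Thus $\|X_v-X\|=o(1)$. Because $\tilde H^v=U_v\tilde H^0U_v^*$, we have $\gamma_t^v(A)=U_v\gamma_t^0(A_v)U_v^*$. Therefore
\begin{align*}
\omega_L\big(B_1\gamma_t^v(A)B_2\big)&=\Tr\big(U_v^*\rho U_v\,(B_1)_v\,\gamma_t^0(A_v)\,(B_2)_v\big)\\
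&=\Tr\big(U_v^*\rho U_v\,B_1\gamma_t^0(A)B_2\big)+o(1).
\end{align*}
By Lemma \ref{cost},
\begin{equation*}
\|U_v^*\rho U_v-\rho\|_1\leq c|y|\,|t|^{-1/4}=o(1).
\end{equation*}
So the right-hand sides of \eqref{one} and \eqref{two} differ by $o(1)$. We finish by letting $L\to\infty$.
\end{proof}

\noindent{\it Proof of Theorem \ref{mixing}.}
Since $G_t(B_1,1,B_2)=\omega(B_1B_2)$, we may subtract a constant from $A$ and assume that $\omega(A)=0$. For each fixed $n$, Proposition \ref{shift} and linearity give
\begin{equation*}
\limsup_{|t|\to\infty}|G_t(B_1,A,B_2)|=\limsup_{|t|\to\infty}|G_t(B_1,\bar A_n,B_2)|.
\end{equation*}
We have $\|\tau_t(\bar A_n)\|\leq\|A\|$ and $|\tau_t(\bar A_n)|_L=|\bar A_n|_L\leq\omega_L(\bar A_n^*\bar A_n)^{1/2}$. Lemma \ref{insert} thus shows that, for every $t$ and $\ve>0$,
\begin{equation*}
|G_t(B_1,\bar A_n,B_2)|\leq\ve\|A\|+c_\ve\,\omega(\bar A_n^*\bar A_n)^{1/2}.
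\end{equation*}
The constant $c_\ve$ does not depend on $n$ or $t$. Let $n\to\infty$, use \eqref{ergodic}, and then let $\ve\to0$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{return}.}
We may assume that $A=A^*$, $\|A\|\leq1$ and $\omega(A)=0$. Let $s:=\sup_L\Ent(\sigma_L|\rho_L)$. If $Z$ is self-adjoint and $\|Z\|\leq2$, then \eqref{entropy} gives, for every $\lambda>0$,
\begin{equation}\label{transfer}
(\Tr\sigma_LZ)^2\leq\Tr\sigma_LZ^2\leq\frac s\lambda+c_\lambda\,\omega_L(Z^2).
\end{equation}

We first show that the inner limit exists. Fix $t$ and take $Z:=\tau_t(A)-\hat\gamma_t(A)$. Then
\begin{equation*}
Z^2=\tau_t(A)Z+Z\tau_t(A)-\big(\tau_t(A^2)-\hat\gamma_t(A^2)\big),
\end{equation*}
and $\omega_L(\tau_t(A)Z)=\omega_L(A\,\tau_{-t}(Z))$. Apply Proposition \ref{approx} to $A$ and $A^2$, and use Lemma \ref{insert}. This shows that $\limsup_L\omega_L(Z^2)\to0$ as $R\to\infty$. By \eqref{transfer}, the same is true of $\limsup_L|\Tr\sigma_LZ|$. Since $\Tr\sigma_L\hat\gamma_t(A)$ converges by assumption, the limit
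\begin{equation*}
q(t):=\lim_{L\to\infty}\Tr\sigma_L\tau_t(A)
\end{equation*}
exists.

Suppose that $q(t)$ does not tend to zero. After replacing $A$ by $-A$ if necessary, there is a $\delta>0$ such that $q(t)\geq\delta$ on an unbounded set of times.Theorem \ref{mixing} gives $G_t(A,A,1)\to0$. So, for any $n$, we can choose $t_1,\dots,t_n$ in this set with $|G_{t_j-t_i}(A,A,1)|\leq1/n$ whenever $i\neq j$. Take $Z:=n^{-1}\sum_j\tau_{t_j}(A)$. Then $\lim_L\omega_L(Z^2)\leq2/n$, and \eqref{transfer} yields
\begin{equation*}
\delta^2\leq\frac s\lambda+\frac{2c_\lambda}n.
\end{equation*}
Letting $n\to\infty$ and then $\lambda\to\infty$, we reach a contradiction. \qed

\section{Some extensions.}

We end with two applications of the results above, and with a wider class of gases to which the proofs apply.

\begin{example}
Let $(\pi,\xi)$ be the GNS representation and cyclic vector of $\omega$. By \eqref{cauchy}, the bounded family $\pi(\hat\gamma_t(A))$ converges weakly as $R\to\infty$. Its limit $A(t)$ belongs to $\pi(\sA_\loc)''$ and is determined by
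\begin{equation*}
\langle\pi(B_1^*)\xi,A(t)\pi(B_2)\xi\rangle=G_t(B_1,A,B_2).
\end{equation*}
Theorem \ref{mixing} says that $A(t)\to\omega(A)1$ weakly as $|t|\to\infty$. Since $\|A(t)\|\leq\|A\|$, the expectation of $A(t)$ converges to $\omega(A)$ in every normal state. Moreover, $[A(t),\pi(B)]\to0$ weakly for all local $A$ and $B$, so the evolution is weakly asymptotically abelian. Taking $A=a(f)$ and $B_1=a^*(g)$, with $f$ and $g$ of compact support, we see that the one-particle Green function tends to zero.
\end{example}

\begin{example}
Let $\sigma_L$ be the Gibbs state of $H_L+Q$. By the Peierls--Bogoliubov inequality,
\begin{equation*}
\Ent(\sigma_L|\rho_L)\leq\beta\big(\omega_L(Q)-\Tr\sigma_LQ\big).
\end{equation*}
This is bounded in $L$ if $Q\in\sA_\loc$ is self-adjoint. By Proposition \ref{moments}, it is also bounded if $Q=\sum_iu(x_i)$, where $u\geq0$ is bounded and has compact support. Corollary \ref{return} then applies along any subsequence on which $\sigma_L$ converges locally. Thus a gas which is in equilibrium with such a barrier, of any height and width, relaxes to $\omega$ once the barrier is removed.
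\end{example}

\begin{example}
Take finitely many species of fermions, labelled by $b$, with masses $m_b>0$ and chemical potentials $\mu_b$. Let them interact through smooth even potentials $V_{bb'}=V_{b'b}$ supported in $[-1,1]$. This includes particles with spin. Theorems \ref{limit} and \ref{mixing} and Corollary \ref{return} remain true, with the following changes to the proofs.

Lemma \ref{exclusion} is applied to each species. In Proposition \ref{moments}, the energy--entropy inequality is summed over the species as well as over the momenta. The modes $a_k$ carry a species label. Each particle number $N_b$ commutes with $H$, so the one-particle density matrix is still diagonal. In Proposition \ref{static}, the rotation acts only on the index of the copy. Finally, the boost multiplies a particle of species $b$ by $e^{im_bv\chi_R}$, and
\begin{equation*}
H^v=H-vP+\frac12v^2\sum_bm_bN_b.
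\end{equation*}
All species are therefore shifted by the same amount $vt$, which is what Proposition \ref{shift} uses. In particular, a mixture of heavy and light fermions returns to equilibrium whatever the ratio of the masses.
\end{example}

\end{document}
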